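\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\LP}{\mathcal{L-P}}
\newcommand{\bR}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\de}{\delta}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Between Newton's and Hutchinson's inequalities]{Between Newton's and Hutchinson's inequalities: a two-sided criterion of real-rootedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1923 J.~I.~Hutchinson proved that a polynomial $a_0+a_1x+\dots+a_nx^n$ with positive coefficients is real-rooted if all the numbers $\de_k=\log(a_k^2/a_{k-1}a_{k+1})$ are at least $\log4$. Newton's necessary condition allows them to be of order $1/n$. We close this gap up to an absolute constant. Our criterion bounds the $j$th difference of the sequence $\de$ at the index $k$ by $j!\,\de_k(\de_k/L)^j$ for $1\le j\le L/\de_k$. With $L=100$ these inequalities imply real-rootedness, and with a smaller absolute constant $L$ they follow from it. The same holds for entire functions of the Laguerre--P\'olya class. As a consequence, there is an absolute constant $s_0$ such that the map $a_k\mapsto a_k^s$ preserves real-rootedness in all degrees for every real $s\ge s_0$. No exponent $1<s<2$ has this property.
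\end{abstract}

\keywords{real-rooted polynomials, Laguerre--P\'olya class, Hadamard powers}
\subjclass[2020]{Primary 30C15; Secondary 26C10, 30D15}
\maketitle

\section{Introduction}

Throughout the paper $f(x)=\sum_{k=0}^na_kx^k$ is a polynomial or a power series ($n=\infty$) with positive coefficients. We call $f$ \emph{hyperbolic} if it belongs to the Laguerre--P\'olya class $\LP^+$, i.e. if it is a locally uniform limit of polynomials with only negative zeros. Set
$$\de_k=\log\frac{a_k^2}{a_{k-1}a_{k+1}},\qquad 0<k<n.$$
These numbers determine $f$ up to a constant factor and a scaling of $x$, so they decide whether $f$ is hyperbolic.

Two classical tests are stated in these terms. By Newton's inequalities, a hyperbolic polynomial satisfies
\begin{equation}\label{eq:N}
\de_k\ge\log\frac{(k+1)(n-k+1)}{k(n-k)}.
\end{equation}
Extending the work of G.~H.~Hardy \cite{Ha} and M.~Petrovitch \cite{Pe}, J.~I.~Hutchinson \cite{Hu} proved that $f$ is hyperbolic if
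\begin{equation}\label{eq:H}
\de_k\ge\log4\quad\text{for all }k.
\end{equation}
V.~Kostov and B.~Shapiro \cite{KS} showed that \eqref{eq:N} and \eqref{eq:H} give the best outer and inner polyhedral cones for the logarithmic image of the set of hyperbolic polynomials. For $k$ near $n/2$ the two bounds differ by a factor of order $n$.

Under additional hypotheses the number $4$ can be lowered to the constant $3.2336\dots$ attached to the partial theta function, see \cite{KLV,NV}. By \cite{KS}, this constant also governs the functions with hyperbolic sections. However, all tests of Hutchinson's type known to us keep $\de_k$ away from $0$. They do not apply to any entire function of positive order, and they say nothing about most of the range between \eqref{eq:N} and \eqref{eq:H}. Exact criteria do exist, but they involve determinants of unbounded size. This suggests the following question.

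\begin{problem}\label{pr:1}
Find explicit inequalities for the $\de_k$, containing one constant independent of the degree, which are sufficient for hyperbolicity for one value of the constant and necessary for another.
\end{problem}

Below we solve Problem~\ref{pr:1}. It turns out that $\de_k$ may be as small as we like, provided that it varies smoothly on the scale $1/\de_k$. Introduce the central differences
$$D^j\de_k=\sum_{i=0}^j(-1)^{j-i}\binom ji\de_{k-\lfloor j/2\rfloor+i}.$$
Given $L>0$, we say that $f$ is \emph{$L$-regular at $k$} if $\de_k>0$ and
\begin{equation}\label{eq:reg}
|D^j\de_k|\le j!\,\de_k\Big(\frac{\de_k}{L}\Big)^j\qquad\text{for all integers }1\le j\le\frac L{\de_k}.
\end{equation}
It is part of the condition that these differences be defined, i.e. that they involve only indices strictly between $0$ and $n$. In particular,
\begin{equation}\label{eq:low}
\de_k>L/(2k).
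\end{equation}
We call $f$ \emph{$L$-regular} if it is $L$-regular at every $0<k<n$. The condition becomes stronger as $L$ grows, and it is empty when $\de_k>L$.

Our first main result contains Hutchinson's theorem.

\begin{theorem}\label{th:suff}
Call an index $0<k<n$ \emph{good} if $\de_k\ge\log4$ or $f$ is $100$-regular at $k$. If all indices are good, then $f$ is hyperbolic. More generally, if all $\de_k$ are non-negative and only $m<\infty$ indices fail to be good, then $f$ is entire and has at most $2m$ non-real zeros.
\end{theorem}

The second main result is the converse. It holds even for zeros in a sector.

\begin{theorem}\label{th:nec}
There is an absolute constant $L_0>0$ such that every hyperbolic $f$ is $L_0$-regular. More generally, for each $0\le\vartheta<\pi/3$ there is $L_\vartheta>0$ such that $f$ is $L_\vartheta$-regular whenever it is a locally uniform limit of real polynomials with all zeros in the sector $|\arg(-x)|\le\vartheta$.
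\end{theorem}

The \emph{Hadamard power} $f^{[s]}(x)=\sum a_k^sx^k$, $s>0$, has the numbers $s\de_k$ in place of $\de_k$. Hence
\begin{equation}\label{eq:scale}
f\text{ is $L$-regular at }k\iff f^{[s]}\text{ is $sL$-regular at }k.
\end{equation}
The two theorems therefore describe the logarithmic image studied in \cite{KS} up to a dilation which does not depend on the degree.

\begin{corollary}
Let $\mathcal H_n$ and $\mathcal R_n$ be the sets of vectors $(\de_1,\dots,\de_{n-1})$ of hyperbolic and of $1$-regular polynomials of degree $n$. Then $100\,\mathcal R_n\subset\mathcal H_n\subset L_0\,\mathcal R_n$ for all $n$.
\end{corollary}

By a theorem of E.~Mal\'o \cite{Ma} from 1895, $f^{[s]}$ is hyperbolic if $f$ is hyperbolic and $s$ is a positive integer. Y.~Wang and B.~Zhang \cite{WZ} showed that this can fail for non-integer $s>1$, and that it holds beyond a threshold depending on the degree. (Combining \eqref{eq:N} and \eqref{eq:H} gives a threshold of order $n$.) The real Hadamard powers of the two functions $(1+x)^n$ and $e^x$ are the subject of a recent preprint of Z.~Kabluchko and A.~Marynych \cite{KM}. For positive semidefinite $n\times n$ matrices the analogous threshold equals $n-2$, see \cite{FH}. For hyperbolic polynomials it turns out to be bounded.

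\begin{theorem}\label{th:pow}
{\rm(i)} There is an absolute constant $s_0$ such that $f^{[s]}$ is hyperbolic for every hyperbolic $f$ and every real $s\ge s_0$.

{\rm(ii)} For each $\vartheta<\pi/3$ there is $s_\vartheta$ such that $p^{[s]}$ is hyperbolic for all $s\ge s_\vartheta$ and all polynomials $p$ with positive coefficients and with all zeros in $|\arg(-x)|\le\vartheta$.

{\rm(iii)} For every $1<s<2$ there is a hyperbolic polynomial $p$ such that $p^{[s]}$ is not hyperbolic.
\end{theorem}

The polynomial $1+x+x^2$ shows that the angle $\pi/3$ in Theorems~\ref{th:nec} and \ref{th:pow} is sharp. The constants are not optimized. The number $L_0$ is effective but very small, and by \eqref{eq:low} Theorem~\ref{th:suff} applies directly only to functions of order at most $1/50$.

\begin{remark}
Let $\de_k=\int_0^\infty d\mu(t)/(k+t)$ with a positive measure $\mu$, and let $\de_1\ge200$. Then $100/\de_k\le k/2$, and $|D^j\de_k|\le j!\,\de_k(2/k)^j$ for $j\le k/2$. So $f$ is hyperbolic. Its order is positive when $\mu$ is finite.

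For the partial theta function $\sum q^{k(k+1)/2}x^k$, $0<q<1$, one has $\de_k=\log(1/q)$. Theorem~\ref{th:suff} bounds the number of its non-real zeros by $100/\log(1/q)$. By \cite{Ko}, this is the true order of magnitude as $q\to1$.
\end{remark}

\begin{remark}
Differences of unbounded order are needed. Fix $J$ and $L$, take $a_k=\binom nk^s$ with $s=4L/L_0$, and multiply the middle coefficient by $\exp(n^{-J-2})$. For large $n$ the inequalities \eqref{eq:reg} with $j\le J$ still hold. But at the middle index the difference of order $\lfloor L_0/\de_k\rfloor$ becomes exponentially large in $n$. By Theorem~\ref{th:nec} the polynomial is not hyperbolic.
\end{remark}

Our tools are classical: summation by residues \cite{Li}, the saddle point method \cite{Da}, and the interpretation of a hyperbolic polynomial as a sum of independent random variables, see \cite{Pi}. The case $j=1$, $\vartheta=0$ of Theorem~\ref{th:nec} is close to the cubic inequalities of E.~Hillion and O.~Johnson \cite{HJ}. Theorem~\ref{th:pow}(iii) is proved in Section~3, and everything else in Section~2.

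\section{Proofs}

We begin with Theorem~\ref{th:suff}. Say that an entire function $f$ has a \emph{gap at $k$} if for some $r>0$ it has exactly $k$ zeros in $|x|<r$ and none on $|x|=r$. We shall produce a gap from a single index. When $\de_k$ is large this is elementary.

\begin{lemma}\label{lm:large}
Let $f$ be entire with all $\de_i\ge0$. If $\de_k>\log4$, then $f$ has a gap at $k$.
\end{lemma}

\begin{proof}
Put $r=(a_{k-1}/a_{k+1})^{1/2}$ and $w_j=a_{k+j}r^j/a_k$, with $w_j=0$ for the missing coefficients. Then $w_0=1$ and $w_{\pm1}=\rho:=e^{-\de_k/2}<1/2$. By log-concavity, $w_j\rho^{-j}$ is non-increasing for $j\ge1$. Hence $\frac12+\sum_{j\ge1}w_j\cos j\theta$ is a convex combination of the numbers $\frac12+\re\sum_{j=1}^lz^j$, where $z=\rho e^{i\theta}$ and $1\le l\le\infty$. Each of them equals
$$\frac{1-\rho^2}{2|1-z|^2}-\re\frac{z^{l+1}}{1-z}\ge\frac1{|1-z|}\Big(\frac{1-\rho}2-\rho^2\Big)>0.$$
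The same holds for the $w_{-j}$. Thus $\re(x^{-k}f(x))>0$ on $|x|=r$, and the argument principle applies.
\end{proof}

When $\de_k$ is small, the terms of $f$ cancel almost completely on the negative axis. To control this cancellation we interpolate the coefficients.

\begin{lemma}\label{lm:int}
Let $f$ be $100$-regular at $k$, and let $\de:=\de_k\le\log4$. Then there is a real polynomial $\phi$ such that $\phi(j)=\log a_{k+j}$ for all integers $|j|\le12/\de$ and
\begin{equation}\label{eq:phi}
|\phi''(t)+\de|\le\de/5\qquad\text{for all complex }|t|\le12/\de.
\end{equation}
\end{lemma}

\begin{proof}
Set $R=100/\de>72$ and $J=\lfloor R\rfloor$. Let $x_0,x_1,x_2,\dots$ be the sequence $0,1,-1,2,-2,\dots$, and let $\phi$ interpolate $j\mapsto\log a_{k+j}$ at $x_0,\dots,x_{J+2}$. Newton's interpolation formula gives
$$\phi(t)=\log a_k+t\log\frac{a_{k+1}}{a_k}-\frac\de2t(t-1)-\sum_{j=1}^J\frac{D^j\de_k}{(j+2)!}\prod_{i=0}^{j+1}(t-x_i).$$
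The second derivative of the last product is a sum of $(j+2)(j+1)$ products of $j$ factors. Since $|x_i|$ is non-decreasing, \eqref{eq:reg} yields
$$|\phi''(t)+\de|\le\de\sum_{j=1}^J\prod_{i=2}^{j+1}\frac{|t|+|x_i|}R.$$
Let $|t|\le0.12R$. The factor with $i=2$ is less than $0.14$, and the one with $i=3$ is less than $0.15$. All the others are less than $0.64$, because $|x_i|\le R/2+1$. So the sum is less than $0.14(1+0.15/0.36)<1/5$.
\end{proof}

The next lemma is the core of the proof.

\begin{lemma}\label{lm:gap}
Let $f$ be entire with all $\de_i\ge0$. If $\de_k\le\log4$ and $f$ is $100$-regular at $k$, then $f$ has a gap at $k$.
\end{lemma}

\begin{proof}
Let $\de=\de_k<1.39$ and take $\phi$ from Lemma~\ref{lm:int}. Below $\xi$ denotes various complex numbers with $|\xi|\le1/5$. All points $t$ that we use lie in the disk \eqref{eq:phi}.

\emph{Step 1. Choice of the circle.} For real $c$ with $|c|\le0.4/\de$ put
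$$\phi_c(t)=\phi(t)-\phi(c)-\phi'(c)(t-c).$$
Then $\phi_c'(t)=-\de(t-c)(1+\xi)$. By Rouch\'e's theorem, for $0\le\theta\le\pi$ the equation $\phi_c'(t)+i\theta=0$ has exactly one solution $t_\theta$ in $|t-c|<5/\de$. It depends smoothly on $\theta$ and $c$, and it satisfies
\begin{equation}\label{eq:saddle}
|t_\theta-c-i\theta/\de|\le\theta/(4\de).
\end{equation}
In particular,
\begin{equation}\label{eq:pos}
|\re t_\theta|\le1.2/\de,\qquad0\le\im t_\theta\le4/\de,\qquad y:=\im t_\pi\ge2.35/\de>1.69.
\end{equation}
Set $h(\theta)=\phi_c(t_\theta)+i\theta t_\theta$. Then $h(0)=0$ and $h'(\theta)=it_\theta$, so \eqref{eq:saddle} gives
$$\Big|h(\pi)-i\pi c+\frac{\pi^2}{2\de}\Big|\le\frac{\pi^2}{8\de}.$$
Since $0.4>\pi/8$, the number $\im h(\pi)$ has opposite signs at $c=\pm0.4/\de$. We fix $c$ so that $h(\pi)$ is real, and put $M=e^{h(\pi)}$. As $\re h$ is decreasing,
\begin{equation}\label{eq:M}
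|e^{h(\theta)}|\ge M\ge e^{-6.2/\de}\qquad(0\le\theta\le\pi).
\end{equation}

Let $r=e^{-\phi'(c)}$. Up to a positive constant, $e^{-ik\theta}f(re^{i\theta})$ equals $S(\theta)=\sum_jw_je^{ij\theta}$, where the sequence $w_j$ is log-concave and $w_j=e^{\phi_c(j)}$ for $|j|\le12/\de$. We claim that
\begin{equation}\label{eq:goal}
\re\big(S(\theta)e^{-h(\theta)}\big)>0\qquad(0\le\theta\le\pi).
\end{equation}
This implies the lemma. Indeed, $S$ and $h$ are real at $0$ and at $\pi$. So by \eqref{eq:goal} the function $S$ does not vanish on $[0,\pi]$, and the increment of its argument there is zero. By conjugation the same is true on $[-\pi,0]$.

\emph{Step 2. Passing to integrals.} Choose $A,B\in\frac12+\mathbb Z$ such that $c-A$ and $B-c$ lie in $[8/\de,8/\de+1]$. Then $|A|,|B|\le9.8/\de$ and $\phi_c(A),\phi_c(B)\le-25.6/\de$. For real $|v|\le4/\de$ Taylor's formula gives
\begin{equation}\label{eq:side}
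\re\phi_c(B+iv)\le\phi_c(B)+0.6\,\de v^2\le-16/\de,
\end{equation}
and likewise at $A$. Put $G=\sqrt{2\pi/\de}$. We have $w_{B+1/2}\le e^{-25.6/\de}$ and $w_{B+1/2}/w_{B-1/2}\le e^{-6.4}$, and similarly at $A$. By log-concavity and \eqref{eq:M},
\begin{equation}\label{eq:tail}
\sum_{j\notin(A,B)}w_j\le3e^{-25.6/\de}\le0.001\,MG.
\end{equation}
Define
$$I(\theta)=\int_A^Be^{\phi_c(t)+i\theta t}\,dt,\qquad T(\beta)=\int_A^B\frac{e^{\phi_c(t)+i\beta t}}{1-e^{2\pi it}}\,dt,$$
where the paths run in the upper half-plane. Note that $T(\theta)=I(\theta)+T(2\pi+\theta)$. Integrating $e^{\phi_c(t)+i\theta t}/(e^{2\pi it}-1)$ over a closed contour through $A$ and $B$, we get
\begin{equation}\label{eq:res}
\sum_{A<j<B}w_je^{ij\theta}=I(\theta)+T(2\pi+\theta)+\overline{T(2\pi-\theta)}.
\end{equation}

\emph{Step 3. Estimates of the integrals.} We use paths made of two vertical segments and one horizontal segment. The latter passes through $t_\theta$ for $I(\theta)$, and through $t_\pi$ for $T(\beta)$, $\beta\ge\pi$. On the vertical segments $|1-e^{2\pi it}|\ge1$. By \eqref{eq:side} and \eqref{eq:M}, each of them contributes at most
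$$\frac4\de e^{-16/\de}\le\frac{4e^{-9.8/\de}}{\sqrt{2\pi\de}}MG\le0.002\,MG.$$
On the horizontal segment through $t_\theta$ write $t=t_\theta+x$ and $e^{\phi_c(t)+i\theta t}=e^{h(\theta)}g_\theta(x)$. Then $g_\theta(x)=e^{-\de x^2(1+\xi)/2}$, and by \eqref{eq:saddle} the range of $x$ contains $[-7/\de,7/\de]$. Extend $g_\theta$ by zero to $\bR$. Since $|e^z-1|\le e^{|z|}-1$,
$$\int_\bR|g_\theta(x)-e^{-\de x^2/2}|\,dx\le\big(\sqrt{5/4}-1+e^{-24/\de}\big)G\le0.12\,G.$$
On the horizontal segment through $t_\pi$ we also have $|e^{2\pi it}|=e^{-2\pi y}<10^{-4}$. Consequently,
\begin{align}
|I(\theta)-Ge^{h(\theta)}|&\le0.13\,G|e^{h(\theta)}|,\label{eq:I}\\
|T(\pi+\alpha)-MGe^{i\alpha t_\pi-\alpha^2/(2\de)}|&\le0.13\,MG\qquad(\alpha\ge0).\label{eq:T}
\end{align}

\emph{Step 4. Conclusion.} For $T(2\pi+\theta)$ the main term in \eqref{eq:T} has modulus at most $MGe^{-\pi y}<0.006\,MG$. Now let $\alpha=\pi-\theta$. From \eqref{eq:M} and \eqref{eq:tail}--\eqref{eq:T} we obtain
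$$\big|G^{-1}S(\theta)e^{-h(\theta)}-1-e^{\zeta}\big|\le0.4,\qquad\zeta=h(\pi)-h(\theta)-i\alpha\overline{t_\pi}-\frac{\alpha^2}{2\de}.$$
Since $h'(\theta)=it_\theta$, the bounds \eqref{eq:pos} give $\re\zeta\le-2.35\,\alpha/\de$ and $|\im\zeta|\le2.4\,\alpha/\de$. If $\re e^\zeta<0$, then $|\im\zeta|>\pi/2$, and so $\re\zeta<-1.5$. Thus $\re e^\zeta>-1/4$ in all cases, and \eqref{eq:goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:suff}]
If $n=\infty$, then $\de_k\ge50/k$ for large $k$ by \eqref{eq:low}. Hence $a_{k+1}/a_k=O(k^{-50})$, and $f$ is entire of order at most $1/50$.

Let $s>1$ and let $k$ be good. Either $s\de_k>\log4$, or $f^{[s]}$ is $100$-regular at $k$ by \eqref{eq:scale}. By Lemmas~\ref{lm:large} and \ref{lm:gap}, $f^{[s]}$ has a gap at $k$. It also has a gap at $0$, and at $n$ if $n$ is finite.

Order the zeros of $f^{[s]}$ by modulus. If there are gaps at $k-1$ and $k$, then the $k$th zero is the only one with its modulus, so it is real. Hence $f^{[s]}$ has at most $2m$ non-real zeros. Letting $s\to1$ and using Hurwitz's theorem, we get the same bound for $f$. If $m=0$, then $f$ has order less than $1$ and only negative zeros, so $f\in\LP^+$.
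\end{proof}

We turn to Theorem~\ref{th:nec}. Let $p$ be a real polynomial with $p(0)>0$ and all zeros in $|\arg(-x)|\le\vartheta<\pi/3$. Fix $0<k<n$. Rescaling $p$ and $x$, we may assume that $p(1)=1$ and $p'(1)=k$. Then $p$ is a product of factors $b_0+b_1x+b_2x^2$ such that
\begin{equation}\label{eq:b}
b_0,b_1>0,\qquad b_2\ge0,\qquad b_0+b_1+b_2=1,\qquad 1-\frac{b_0b_2}{b_1^2}\ge\kappa:=1-\frac1{4\cos^2\vartheta}>0.
\end{equation}
Thus $a_j=\mathbb P(X=j)$, where $X=\sum X_i$ is a sum of independent random variables with values in $\{0,1,2\}$, and $\bE X=k$. The variance $V$ of $X$ is the sum of the numbers
$$v=b_1(b_0+b_2)+4b_0b_2$$
over all factors. We denote by $X'=\sum X_i'$ an independent copy of $X$. The first lemma shows that $\de_k$ can be small only if $V$ is large.

\begin{lemma}\label{lm:small}
One has $\de_k\ge\exp(-27\,Ve^{2\sqrt V}/\kappa)$.
\end{lemma}

\begin{proof}
The Toeplitz matrix $(a_{y-x})$ is the product of the Toeplitz matrices of the factors, taken in any order. Its minor with rows $0,1$ and columns $k,k+1$ is $\Delta=a_k^2-a_{k-1}a_{k+1}$. For one factor, the minor with rows $x<x'$ and columns $y<y'$ equals $b_{y-x}b_{y'-x'}$, with a single exception: if $x'=y=x+1$ and $y'=x+2$, it equals $b_1^2-b_0b_2$. All these minors are non-negative, so by the Cauchy--Binet formula the sequence $a_j$ is log-concave.

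Let $\kappa_i$ be the value of $1-b_0b_2/b_1^2$ for the $i$th factor. Let $Z$ be the sum of $\log(1/\kappa_i)$ over those $i$ for which $X_i=X_i'=1$. The Cauchy--Binet formula gives
$$\Delta\ge\bE\big(e^{-Z}\,\mathbf1_{\mathcal E}\,\mathbf1_{\mathcal P}\big),$$
where $\mathcal E$ is the event $X=X'=k$, and $\mathcal P$ is the event that all partial sums of the $X_i'-X_i$ are non-negative.

Let $N$ be the number of $i$ with $X_i\ne X_i'$. Any finite sequence with zero sum has a cyclic shift with non-negative partial sums. So on $\mathcal E$ the proportion of orders of the factors for which $\mathcal P$ holds is at least $1/\max(N,1)\ge e^{-N}$. Averaging over the orders and using Jensen's inequality together with $\mathbb P(\mathcal E)=a_k^2$, we get
$$\de_k\ge1-e^{-\de_k}=\Delta/a_k^2\ge\exp\big(-\bE(N+Z)/a_k^2\big).$$
Here $\bE N\le\sum\bE(X_i-X_i')^2=2V$. Since $\log(1/\kappa_i)\le(1-\kappa_i)/\kappa$, we also have $\bE Z\le\sum b_0b_2/\kappa\le V/\kappa$. So $\bE(N+Z)\le3V/\kappa$.

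It remains to bound $a_k$ from below. Log-concavity, followed by Gibbs' inequality with the probability distribution $2^{-|j-k|}/3$ on $\mathbb Z$, gives
$$\log a_k\ge\bE\log a_X\ge-\log3-\bE|X-k|\ge-\log3-\sqrt V.\qedhere$$
\end{proof}

For large $V$ we prove a converse of Lemma~\ref{lm:int}.

\begin{lemma}\label{lm:big}
There are absolute constants $V_0,\gamma>0$ with the following property. If $V\ge V_0$, then there is a function $\phi$, analytic in $|t|\le\gamma V$ and real on the real axis, such that $a_{k+j}=e^{\phi(j)}$ for all integers $|j|\le\gamma V$ and
$$|\phi''(t)+1/V|\le1/(2V)\qquad\text{for }|t|\le\gamma V.$$
In particular, $0\le k+j\le n$ for these $j$.
\end{lemma}

\begin{proof}
Put $F(w)=\bE e^{w(X-k)}$, and let $K=\log F$ near $w=0$. Then $K(0)=K'(0)=0$ and
$$K''(w)=\sum_i\frac{\bE\big((X_i-X_i')^2e^{w(X_i+X_i')}\big)}{2(\bE e^{wX_i})^2}.$$
Since $0\le X_i\le2$, there is an absolute constant $0<\varepsilon<1$ such that $K$ is analytic in $|w|\le2\varepsilon$ and
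\begin{equation}\label{eq:K}
|K''(w)-V|\le V/10\qquad(|w|\le2\varepsilon).
\end{equation}
By \eqref{eq:b} we have $b_0b_2\le b_1\sqrt{b_0b_2}\le b_1(b_0+b_2)/2$, so $v\le3b_1(b_0+b_2)$. Hence
$$|b_0+b_1e^{i\theta}+b_2e^{2i\theta}|^2\le1-2b_1(b_0+b_2)(1-\cos\theta)\le e^{-4v\theta^2/(3\pi^2)}\qquad(|\theta|\le\pi).$$
Apply this to the factors of $p(e^ux)/p(e^u)$, whose variances add up to $K''(u)$. We find that for real $u$ and $\theta$
\begin{equation}\label{eq:decay}
|F(u+i\theta)|\le e^{K(u)-V\theta^2/20}\qquad(|u|\le\varepsilon,\ |\theta|\le\pi).
\end{equation}

The entire function
$$a(t)=\frac1{2\pi i}\int_{-i\pi}^{i\pi}F(w)e^{-tw}\,dw$$
is real on the real axis, and $a(j)=\mathbb P(X=k+j)$ for every integer $j$. Fix $\eta>0$ with $8\eta^2+4\eta\le\varepsilon^2/160$, and let $|t|\le\eta V$. By \eqref{eq:K} and Rouch\'e's theorem, the equation $K'(w)=t$ has exactly one solution $w_0=w_0(t)$ in $|w|<\varepsilon$, and $|w_0|\le2\eta$. The analytic function $\Lambda(t)=K(w_0)-tw_0$ satisfies
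$$|\Lambda(t)|\le5\eta^2V,\qquad\Lambda''(t)=-1/K''(w_0).$$

Move the path of integration to the broken line with vertices $-i\pi$, $\re w_0-i\pi$, $\re w_0+i\pi$, $i\pi$. On the part $w=w_0+i\theta$, $|\theta|\le\varepsilon$, the integrand equals $e^{\Lambda(t)}e^{-V\theta^2(1+\xi)/2}$ with $|\xi|\le1/10$. As in Step~3 above, this part contributes $e^{\Lambda(t)}(2\pi V)^{-1/2}$ with a relative error at most $\sqrt{10/9}-1+e^{-V\varepsilon^2/2}$.

On the rest of the path $|\re w|\le2\eta$ and $|\im w|\ge\varepsilon/2$. By \eqref{eq:decay} the modulus of the integrand there is at most
$$e^{V(3\eta^2+4\eta-\varepsilon^2/80)}\le|e^{\Lambda(t)}|\,e^{-V\varepsilon^2/160}.$$
So once $V$ exceeds an absolute constant,
$$a(t)=e^{\Lambda(t)}(2\pi V)^{-1/2}(1+E(t)),\qquad|E(t)|\le1/2\qquad(|t|\le\eta V).$$
Take $\phi=\Lambda-\frac12\log(2\pi V)+\log(1+E)$ and $\gamma=\eta/2$. For $|t|\le\gamma V$ Cauchy's inequality gives $\phi''(t)=-1/K''(w_0)+O(V^{-2})$, with an absolute constant. By \eqref{eq:K} the lemma follows if $V_0$ is large enough.
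\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:nec}]
We may assume that $\gamma V_0\ge4$. Take $0<L\le\gamma/8$ smaller than the bound of Lemma~\ref{lm:small} at $V=V_0$. This $L$ depends only on $\vartheta$. We show that $p$ is $L$-regular at $k$.

If $V<V_0$, then $\de_k>L$ and there is nothing to check. Let $V\ge V_0$ and put
$$d(t)=2\phi(t)-\phi(t+1)-\phi(t-1)=-\int_{-1}^1(1-|x|)\phi''(t+x)\,dx.$$
In the disk $|t|\le3\gamma V/4$ we have $|d(t)-1/V|\le1/(2V)$, and $d(i)=\de_{k+i}$ at its integer points. In particular $\de_k\ge1/(2V)$.

If $1\le j\le L/\de_k$, then $j\le\gamma V/4$. So $D^j\de_k$ is defined and equals $d^{(j)}(t)$ for some real $|t|\le\gamma V/4$. Cauchy's inequality on a circle of radius $\gamma V/2$ yields
$$|D^j\de_k|\le\frac{j!}{2V}\Big(\frac2{\gamma V}\Big)^j\le j!\,\de_k\Big(\frac{4\de_k}\gamma\Big)^j\le j!\,\de_k\Big(\frac{\de_k}L\Big)^j.$$

Finally, let $f$ be a limit of such polynomials. The limiting $\de_k$ are positive by \eqref{eq:low}, and the inequalities \eqref{eq:reg} with $j\le L/(2\de_k)$ pass to the limit. So $L_\vartheta=L/2$ works.
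\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:pow}, {\rm(i)} and {\rm(ii)}]
Let $s\ge100/L_\vartheta$. By Theorem~\ref{th:nec} and \eqref{eq:scale}, the $s$th Hadamard power is $100$-regular. By Theorem~\ref{th:suff} it is hyperbolic.
\end{proof}

\section{The critical exponent}

It remains to show that the exponents $1<s<2$ do not preserve hyperbolicity. The obstruction is a complex zero of the variance function $K''$.

\begin{proof}[Proof of Theorem~\ref{th:pow}, {\rm(iii)}]
Since $\pi/s>\pi/2$, we can choose $b>2$ with $\omega:=\arccos(-2/b)<\pi/s$. The polynomial $p(x)=1+bx+x^2$ is hyperbolic. The function $K(w)=\log p(e^w)$ is analytic in the strip $\Omega=\{|\im w|<\pi/s\}$, and
$$K''(w)=\frac{4+2b\cosh w}{(b+2\cosh w)^2}$$
vanishes at the point $i\omega\in\Omega$.

Suppose that $P_N=(p^N)^{[s]}$ is hyperbolic for every $N$. Then
$$h_N(w)=\log P_N(e^{sw})-sNK(w)-\frac{1-s}2\log(2\pi N)+\frac12\log s$$
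is analytic in $\Omega$. It is $O(N)$ on compact subsets of $\Omega$. Indeed, $\log P_N(1)=O(N)$, and $P_N(e^{sw})/P_N(1)$ is a product of $2N$ factors $1-\tau+\tau e^{sw}$ with $0<\tau<1$.

On the real axis $h_N$ has a complete asymptotic expansion. By the saddle point theorem for large powers (\cite{Da}, \cite[Theorem~VIII.8]{FS}), the coefficient of $x^j$ in $p^N$ has the expansion
$$N^{-1/2}e^{N\Lambda(j/N)}\big(g_0(j/N)+g_1(j/N)N^{-1}+\dots\big),$$
uniformly for $j/N$ in compact subsets of $(0,2)$. Here $\Lambda(t)=\min_{u\in\bR}(K(u)-tu)$, the functions $g_i$ are smooth, and $g_0=(|\Lambda''|/2\pi)^{1/2}$.

Let $w\in[-1,1]$. By Chernoff's bound, the terms of $P_N(e^{sw})$ with $j/N$ outside a fixed neighborhood of $K'([-1,1])$ are exponentially negligible. After a smooth cutoff, Poisson's formula replaces the remaining sum by an integral, with a relative error smaller than any power of $N$. Laplace's method then gives, for every $m$ and uniformly on $[-1,1]$,
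$$h_N(w)=\frac{1-s}2\log K''(w)+\sum_{i=1}^{m-1}c_i(w)N^{-i}+O(N^{-m}).$$

Choose $\lambda_1,\dots,\lambda_m$ with $\sum\lambda_l=1$ and $\sum\lambda_l\,l^{-i}=0$ for $0<i<m$. The function $H_N=\sum\lambda_lh_{lN}$ is $O(N)$ on compact subsets of $\Omega$, and
$$H_N=\frac{1-s}2\log K''+O(N^{-m})\quad\text{on }[-1,1].$$
Fix a closed rectangle $\Pi\subset\Omega$ whose interior contains $[-1,1]$ and $i\omega$. By the two-constants theorem there is $\sigma>0$, independent of $m$, such that
$$H_{2N}-H_N=O(N^{1-\sigma(m+1)})\quad\text{on }\Pi.$$
Take $m$ with $\sigma(m+1)\ge2$. Then $H_{2^\nu}$ converges uniformly on $\Pi$ as $\nu\to\infty$. Its limit $H$ is analytic inside $\Pi$ and satisfies $e^{2H/(1-s)}=K''$ there. This is impossible, since $K''(i\omega)=0$.
\end{proof}

The polynomial $(1+x)^2$ rules out all $s<1$. So the set $\mathcal S$ of exponents which preserve hyperbolicity in all degrees satisfies
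$$\{1,2,3,\dots\}\cup[s_0,\infty)\subset\mathcal S\subset\{1\}\cup[2,\infty).$$
By Mal\'o's theorem $\mathcal S$ is closed under addition. Hence a positive answer to the next question needs to be checked only for $2<s<3$.

\begin{problem}
Is $\mathcal S$ equal to $\{1\}\cup[2,\infty)$?
\end{problem}

\begin{problem}
What are the best constants in Theorems~\ref{th:suff} and \ref{th:nec}?
\end{problem}

\end{document}
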